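\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\bO}{\mathbf O}
\newcommand{\bF}{\mathbf F}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\newcommand{\sH}{\mathsf H}
\newcommand{\Gv}{\check G}
\newcommand{\Tv}{\check T}
\newcommand{\Av}{\check A}
\newcommand{\gv}{\check{\mathfrak g}}
\newcommand{\mv}{\check{\mathfrak m}}
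\newcommand{\tv}{\check{\mathfrak t}}
\newcommand{\GN}{\mathrm{GN}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\lambda}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}

\title{The Gaitsgory--Nadler dual group of a spherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Gaitsgory and Nadler describing the irreducible
sheaves that occur in the Hecke translates of the basic sheaf on the space of
quasimaps into an affine spherical variety. It follows that the Weyl group of
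their dual group is the little Weyl group. We go on to show that their group is
conjugate to the subgroup defined combinatorially by Sakellaridis--Venkatesh
and Knop--Schalke.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Reminder on~\cite{gn}}
Let $G$ be a connected reductive group over $\BC$ with Langlands dual group
$\Gv$, and let $X$ be an affine spherical $G$-variety. Set
$\bO=\BC[\![t]\!]\subset\BC(\!(t)\!)=\bF$. Gaitsgory and Nadler~\cite{gn} use
a space $Z$ of meromorphic quasimaps as a model of $X(\bF)/G(\bO)$. It has
strata $Z^\theta$ labeled by the lattice points $\theta$ of a cone $\CV$, which
up to sign is the valuation cone of $X$. Let $\IC^\theta$ be the corresponding
IC-sheaves. Applying the Hecke functors to the basic sheaf $\IC^0$, one obtains
a semisimple category $\mathbf Q(Z)$ with the following properties:

(i) Its irreducible objects are {\em some} of the sheaves $\IC^\theta$, with
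$\theta$ in the image $\Lambda_X$ of the coweight lattice of $G$.

(ii) The fusion product makes $\mathbf Q(Z)$ into the tensor category of
representations of a connected reductive subgroup $\Gv_\GN\subset\Gv$.

The construction does not tell which $\theta$ occur, and so it does not compute
$\Gv_\GN$. According to~\cite[Conjecture~7.3.2]{gn}, every
$\theta\in\Lambda_X\cap\CV$ should occur. Then the Weyl group of $\Gv_\GN$
would be the little Weyl group $W_X$.

\subsection{The dual group}
There is a second candidate for the dual group of $X$. Sakellaridis and
Venkatesh~\cite{sv} built a root datum out of the spherical roots of $X$, and
Knop and Schalke~\cite{ks} proved that the corresponding reductive group maps to
$\Gv$ with finite kernel. We denote the image by $\Gv_X$. This is the group
that enters the relative Langlands program~\cite{sv,bzsv}. Its definition is
combinatorial and makes no reference to sheaves.

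Theorem~\ref{main} below says that the two constructions agree:

(i) The conjecture of Gaitsgory and Nadler holds, and the Weyl group of
$\Gv_\GN$ is $W_X$.

(ii) The subgroups $\Gv_\GN$ and $\Gv_X$ are conjugate under the maximal torus
of $\Gv$.

The variety $X$ is arbitrary. It may be singular, its generic stabilizer may be
disconnected or nonreductive, and it may have spherical roots of type $N$.

\begin{rem}
Our argument has some resemblance to the treatment of $X=(\SO_{N-1}\times\SO_N)/\SO_{N-1}$ by
Braverman, Finkelberg and Travkin~\cite{bft}. They recover all the irreducible
sheaves from the Hecke translates of one basic sheaf, and they control these
translates by purity and by cutting the fiber of the convolution morphism into
attractors of a $\BC^\times$-action, see~\cite[\S\S2.3--2.5]{bft}. In their case
every orbit is open in the support of a Hecke translate. This fails in general,
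and we have no description of the fiber over the base point. We work
with the fiber over a point lying {\em deep} in $\CV$. That fiber
is cut into semi-infinite attractors, and purity shows that the fundamental
class of a suitable one cannot cancel. This produces a new direct summand, which
need not be open in the support.

The principle that $X$ looks horospherical deep in $\CV$ is borrowed from the
theory of asymptotics~\cite[\S5]{sv}. The horospherical degeneration is also the
source of the fiber functor in~\cite{gn}.
\end{rem}

\subsection{Earlier results}
If $X$ is {\em wavefront}, that is, if the dominant coweights of $G$ span $\CV$,
then (i) follows at once from~\cite{gn} by looking at supports. This covers the
symmetric varieties. For these, Chen and Nadler~\cite{cn} identify $\Gv_\GN$
with the group attached to the corresponding real form, and Chen and
Yi~\cite{cy} study the IC-sheaves in detail. The Hecke action for varieties with
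$\Gv_X=\Gv$ and all simple roots of type $T$ is studied by Sakellaridis and
Wang~\cite{sw}. For some families the entire derived category has been
described, see e.g.~\cite{bft} and the recent work~\cite{cdmn} on linear
periods.

For general $X$, the comparison of the two groups in~\cite[\S\S2.2,\,3.2]{sv} is
conditional on a list of axioms for $\Gv_\GN$, one of which is the equality of
Weyl groups in (i). As far as we know, both (i) and (ii) were open in general.
We return to these axioms in~\S\ref{funct}. Our results concern the semisimple
category $\mathbf Q(Z)$; we make no claim about the derived equivalences
conjectured in~\cite{bzsv}.

\section{Hecke translates of the basic sheaf}

\subsection{Spherical varieties}
\label{setup}
We fix a Borel subgroup and a maximal torus $G\supset B\supset T$. Let $U^-$ be
the unipotent radical of the opposite Borel subgroup, $w_0$ the longest element
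of the Weyl group $W$, and $2\rho$ the sum of positive roots. The coweight
lattice $\Lambda$ of $T$ is the weight lattice of $\Tv\subset\Gv$. For a
dominant weight $\chi$ of $G$ let $R_\chi$ be the irreducible $G$-module with
highest weight $\chi$. For a dominant $\la\in\Lambda$ let $V_\la$ be the
irreducible $\Gv$-module with highest weight $\la$, and set $\la^*=-w_0\la$.

Let $X$ be a normal affine spherical $G$-variety with open orbit
$X^\bullet=G/H$. The facts recalled in the next three paragraphs are standard,
see~\cite{b1,k1,k2,lv,t}.

We have $\BC[X]=\bigoplus_{\chi\in\Gamma}R_\chi$ for a finitely generated monoid
$\Gamma$. Set $\Xi=\BZ\Gamma$. The restriction of $\mu\in\Lambda$ to $\Xi$ is
denoted $\bar\mu$. These restrictions form a sublattice
$\Lambda_X\subset\Hom(\Xi,\BZ)$ of finite index. It is the weight lattice of the
subtorus $\Av\subset\Tv$ with Lie algebra $\Xi\otimes\BC$. We write
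$\theta\leq\theta'$ if $\pair{\chi,\theta}\leq\pair{\chi,\theta'}$ for all
$\chi\in\Gamma$. The intervals of this order on $\Hom(\Xi,\BZ)$ are finite. Let
$L\supset T$ be the Levi subgroup whose coroots are the ones vanishing on $\Xi$.
Since $X$ is affine, $L$ is a Levi subgroup of the stabilizer $P$ of the open
$B$-orbit. We denote by $P^-$ the opposite parabolic, by $w_L$ the longest
element of the Weyl group of $L$, and by $2\rho_L$ the sum of the positive roots
of $L$. We also view $2\rho_L$ as a cocharacter of $\Tv$.

The differences $\chi+\chi'-\chi''$ with $R_{\chi''}\subset R_\chi R_{\chi'}$
span a cone $\CT\subset\Xi_\BQ$. Let $\Sigma$ be the set of primitive vectors of
the root lattice of $G$ on the extremal rays of $\CT$. These are the
{\em spherical roots}. They are nonnegative combinations of simple roots, they
are linearly independent, and their pairwise inner products are nonpositive. The
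cone
\[\CV=\{\theta\in\Hom(\Xi,\BR):\ \pair{\sigma,\theta}\geq0\
\text{for all}\ \sigma\in\Sigma\}\]
is the negative of the valuation cone. It is a chamber of the little Weyl group
$W_X$, which is generated by the orthogonal reflections in the spherical roots
(for a $W$-invariant inner product).

A point $x$ of $X$ has components $x_\chi\in R_\chi^*$, and it lies in
$X^\bullet$ iff all of them are nonzero. For $x\in X^\bullet(\bF)$, the order of
pole of $x_\chi\in R_\chi^*\otimes\bF$ is additive in $\chi$. We write it as
$\pair{\chi,p(x)}$. The element $p(x)\in\Hom(\Xi,\BZ)$ lies in $\CV$ and depends
only on the $G(\bO)$-orbit of $x$.

Now we recall the group $\Gv_X$. If $\sigma\in\Sigma$ is a root of $G$, set
$\Ass(\sigma)=\{\sigma^\vee\}$. Otherwise there is a unique decomposition
$\sigma=\gamma_1+\gamma_2$ into strongly orthogonal positive roots such that
$\gamma_1^\vee-\gamma_2^\vee$ is a difference of two simple coroots, and we set
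$\Ass(\sigma)=\{\gamma_1^\vee,\gamma_2^\vee\}$. The following is proved
in~\cite[\S\S6,7,9]{ks}.

\begin{thm}[Knop--Schalke]
\label{KS}
\textup{(a)} The elements of $\Ass(\sigma)$ are orthogonal to $\rho_L$ and have
the same image $\beta_\sigma\in\Lambda_X$. The sum of two of them is not a
coroot.

\textup{(b)} The sets $\Ass(\sigma)$, $\sigma\in\Sigma$, are disjoint, and their
union is linearly independent.

\textup{(c)} There is a connected reductive subgroup $\Gv_X\subset\Gv$ with
maximal torus $\Av$, simple roots $\beta_\sigma$ and simple coroots $\sigma$,
such that a root vector for $\beta_\sigma$ is a sum of nonzero root vectors of
$\gv$, one for each element of $\Ass(\sigma)$. It commutes with the image of a
principal homomorphism $\SL_2\to\check L$.
\end{thm}

\subsection{Quasimaps}
\label{quasi}
Let $C$ be a smooth connected projective curve. The ind-stack $Z$ classifies the
triples $z=(c,\CP,s)$, where $c\in C$, $\CP$ is a $G$-bundle on $C$, and $s$ is
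a section of the associated bundle $X_\CP$ over $C\smallsetminus c$ that lands
generically in $X^\bullet_\CP$. Trivializing $\CP$ on the formal disc at $c$ we
get a loop $x\in X^\bullet(\bF)$, and we set $p(z)=p(x)$.

Let $\theta\in\Hom(\Xi,\BZ)\cap\CV$. The condition $p(z)\leq\theta$ defines a
closed substack $Z_{\leq\theta}$, locally of finite type. Over it, the
components $s_\chi$ are regular sections of
$(R_\chi^*)_\CP(\pair{\chi,\theta}c)$. The stratum $Z^\theta$ is the open
substack of $Z_{\leq\theta}$ where all of them are nowhere vanishing. Thus
$z\in Z^\theta$ iff $p(z)=\theta$ and
$s(C\smallsetminus c)\subset X_\CP^\bullet$.

The stack $Z^\theta$ is smooth. Indeed, the relative spectrum of
$\bigoplus_\chi R_\chi\otimes\CO_C(-\pair{\chi,\theta}c)$ is flat over $C$, and
its fibers are integral and multiplicity free. Hence the open subscheme $\CX$
where no component vanishes is smooth over $C$ with homogeneous fibers. A point
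of $Z^\theta$ is a section of $\CX/G$ over $C$. Its deformations are obstructed
by $H^2$ of a vector bundle on $C$, which is zero.

A quasimap defines an $H$-bundle, hence a $\pi_0(H)$-bundle, over the generic
point of $C$. It is {\em untwisted} if the latter bundle is trivial. For a
connected component $Y$ of $Z^\theta$, let $\IC(Y)$ be the intermediate
extension of the constant perverse sheaf on $Y$. We denote by $\IC^\theta$ the
sum of $\IC(Y)$ over the untwisted components.

For dominant $\la\in\Lambda$ let $G^\la=G(\bO)t^\la G(\bO)$, and let
$G^{\leq\la}$ be its closure. Their quotients by the left action of $G(\bO)$ are
denoted $\Gr^\la\subset\Gr^{\leq\la}$. The Hecke stack $\CH_\la$ classifies the
pairs $(z',z)$ of quasimaps with the same $c$, identified away from $c$ in such
a way that their loops are related by $x=gx'$ with $g\in G^{\leq\la}$. The
{\em type} of $(z',z)$ is the dominant coweight $\la'$ with $g\in G^{\la'}$. The
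projections $\pi_1(z',z)=z'$ and $\pi_2(z',z)=z$ are bundles with fibers
$\Gr^{\leq\la}$ and $\Gr^{\leq\la^*}$. On $\CH_\la$ we have
$p(z)\leq p(z')+\bar\la$. The Hecke functor is
\[\sH_\la(\CF)=\pi_{2*}\big(\CF\mathbin{\wt\boxtimes}\IC(\Gr^{\leq\la})\big).\]
By additivity we get a functor $\sH_V$ for any finite dimensional $\Gv$-module
$V$, and $\sH_V\sH_{V'}\cong\sH_{V\otimes V'}$.

Here is what we need from~\cite{gn}. Our signs are chosen so as to make the
labels dominant.

\begin{thm}[Gaitsgory--Nadler]
\label{GN}
\textup{(a)} The perverse cohomology sheaves of $\sH_V(\IC^0)$ are finite direct
sums of sheaves $\IC^\theta$ with $\theta\in\Lambda_X\cap\CV$. Let
$\Lambda^+_\GN$ be the set of all $\theta$ that occur for some $V$.

\textup{(b)} The subgroup $\Gv_\GN\subset\Gv$ is connected reductive with
maximal torus $\Av$, and $\Lambda_\GN^+$ is the set of its dominant weights, for
a suitable choice of positive roots. The multiplicity of $\IC^\theta$ in
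$\bigoplus_k{}^p\!H^k\sH_V(\IC^0)$ is the multiplicity in $V$ of the irreducible
$\Gv_\GN$-module with highest weight $\theta$.

\textup{(c)} The grading by $k$ corresponds to the grading of $V$ by the
cocharacter $2\rho_L$. In particular, $\Gv_\GN$ centralizes $2\rho_L$.
\end{thm}

Part (c) reflects the construction of the fiber functor: nearby cycles are exact
and commute with the Hecke functors, and the grading is computed on the
horospherical degeneration, cf.~\cite[\S3.2]{sv}. We do not use (c)
before~\S\ref{end}.

\subsection{The main theorem}
We can now state our result.

\begin{thm}
\label{main}
Let $X$ be an affine spherical $G$-variety.

\textup{(a)} We have $\Lambda_\GN^+=\Lambda_X\cap\CV$. In other words, for every
$\theta\in\Lambda_X\cap\CV$, a shift of $\IC^\theta$ is a direct summand of a
Hecke translate of $\IC^0$.

\textup{(b)} The Weyl group of $\Gv_\GN$ is $W_X$.

\textup{(c)} The simple roots of $\Gv_\GN$ are $\beta_\sigma$,
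$\sigma\in\Sigma$, and the simple coroots are the spherical roots.

\textup{(d)} The subgroups $\Gv_\GN$ and $\Gv_X$ of $\Gv$ are conjugate under
$\Tv$. In particular, $\Gv_\GN$ commutes with the image of a principal
homomorphism $\SL_2\to\check L$.
\end{thm}

Parts (a,b) are proved in~\S\ref{weyl} on the basis
of~\S\S\ref{deep}--\ref{purity}. Parts (c,d) are proved in~\S\ref{end} on the
basis of~\S\S\ref{torus}--\ref{roots}.

\subsection{Deep loops}
\label{deep}
The {\em depth} of $\theta\in\Hom(\Xi,\BZ)$ is the infimum of
$\pair{\tau,\theta}$ over the nonzero $\tau\in\CT\cap\Xi$. It is $+\infty$ if
$\Sigma$ is empty. The depth of a loop $x$ is the depth of $p(x)$. A vector in a
free $\bO$-module is {\em primitive} if it is nonzero modulo $t$.

Let $\omega$ be a character of $L$ that is dominant for $G$. The lowest weight
line in $R_\omega^*$ is stable under $P^-$, so every point of $G/P^-$ defines a
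line in $R_\omega^*$. If $\chi$ runs through a finite set of generators of
$\Gamma$, the resulting map $G/P^-\to\prod_\chi\mathbb P(R_\chi^*)$ is a closed
embedding, by the definition of $L$.

\begin{lem}
\label{flag}
Let $x\in X^\bullet(\bF)$ be a loop of depth at least $N\geq1$, and let
$\theta=p(x)$. There is a unique point $\varpi(x)\in(G/P^-)(\bO/t^N)$ whose line
in $R_\chi^*\otimes\bO/t^N$ is spanned by the primitive vector
$y_\chi=t^{\pair{\chi,\theta}}x_\chi$, for every $\chi\in\Gamma$. Similarly,
over $Z^\theta$ the restriction of the universal $G$-bundle to the divisor $Nc$
has a canonical reduction to $P^-$.
\end{lem}

\begin{proof}
The vectors $y_\chi$ form a linear map $y\colon\BC[X]\to\bO$. For $f\in R_\chi$
and $f'\in R_{\chi'}$ write $ff'=\sum_\tau(ff')_\tau$, where
$(ff')_\tau\in R_{\chi+\chi'-\tau}$ and $\tau\in\CT\cap\Xi$. Then
\[y(f)y(f')=\sum_\tau t^{\pair{\tau,\theta}}y\big((ff')_\tau\big)
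\equiv y\big((ff')_0\big)\pmod{t^N}.\]
So modulo $t^N$ the map $y$ is a homomorphism for the Cartan multiplication on
$\bigoplus_\Gamma R_\chi$. The relations of this algebra include the equations
of $G/P^-$ in $\prod_\chi\mathbb P(R_\chi^*)$. Since the $y_\chi$ are primitive,
we obtain a point of $G/P^-$. The same computation applies in families to the
nowhere vanishing sections $s_\chi$.
\end{proof}

Until the end of~\S\ref{purity} we fix a dominant $\la\in\Lambda$. Choose a
finite set $\Omega$ of $G$-dominant characters of $L$ that spans $X^*(L)_\BQ$
and contains a set of generators of $\Gamma$. Put
\[m=\max_{\omega\in\Omega}\pair{\omega,\la-w_0\la}.\]
This number is the same for $\la$ and $\la^*$. We fix $N>2m$ so large that
$G(\bO)$ acts on $\Gr^{\leq\la}$ and on $\Gr^{\leq\la^*}$ through $G(\bO/t^N)$.

For $\varpi\in(G/P^-)(\bO)$ and $g\in G(\bF)$ we define
$\kappa(\varpi,g)\in\Hom(X^*(L),\BZ)$ as follows. Let $y$ generate the line of
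$\varpi$ in $R_\omega^*\otimes\bO$. Then $\pair{\omega,\kappa(\varpi,g)}$ is the
order of pole of $gy$. If $\varpi$ is the base point and
$g\in G(\bO)t^\mu U^-(\bF)$, then $\kappa(\varpi,g)$ is the restriction $[\mu]$
of $\mu$ to $X^*(L)$. By the Iwasawa decomposition, this shows that the
definition is additive in $\omega$. The restriction of $\kappa$ to $\Xi$ is
denoted $\bar\kappa$.

\begin{lem}
\label{reverse}
Let $g\in G^{\leq\la}$, and let $x$ be a loop of depth at least $N$.

\textup{(a)} $\kappa(\varpi,g)$ depends only on $\varpi$ modulo $t^{m+1}$. In
particular, $\kappa(x,g):=\kappa(\varpi(x),g)$ is well defined.

\textup{(b)} We have $p(gx)=p(x)+\bar\kappa(x,g)$.

\textup{(c)} If $gx$ has depth at least $N$ as well, then
$\kappa(gx,g^{-1})=-\kappa(x,g)$.
\end{lem}

\begin{proof}
Let $\omega\in\Omega$, and let $y\in R_\omega^*\otimes\bO$ be primitive. The
order of pole $e$ of $gy$ satisfies
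$\pair{\omega,w_0\la}\leq e\leq\pair{\omega,\la}$. If $y'\equiv y\pmod{t^n}$
with $n>m$, then the order of pole of $g(y-y')$ is at most
$\pair{\omega,\la}-n\leq e+m-n$. Hence the order of pole of $gy'$ is also $e$,
and
\begin{equation}
\label{congr}
t^egy'\equiv t^egy\pmod{t^{n-m}}.
\end{equation}
This proves (a). Now lift $\varpi(x)$ to $\varpi\in(G/P^-)(\bO)$. For
$\chi\in\Omega\cap\Gamma$, the vector $y_\chi$ is congruent modulo $t^N$ to a
generator of the line of $\varpi$. This proves (b).

For (c), consider $g\varpi\in(G/P^-)(\bF)=(G/P^-)(\bO)$. By definition,
$\kappa(g\varpi,g^{-1})=-\kappa(\varpi,g)$. By~\eqref{congr}, the points
$g\varpi$ and $\varpi(gx)$ have the same lines modulo $t^{N-m}$ for all
$\chi\in\Omega\cap\Gamma$, so they are congruent modulo $t^{N-m}$. Since
$N-m>m$, it remains to apply (a) to $g^{-1}\in G^{\leq\la^*}$.
\end{proof}

\subsection{The Hecke correspondence between deep strata}
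\label{corr}
Let $S_\kappa\subset G(\bO)\backslash G(\bF)$ be the union of the semi-infinite
orbits $G(\bO)\backslash G(\bO)t^\mu U^-(\bF)$ with $[\mu]=\kappa$. It is locally
closed and stable under $P^-(\bO)$. According to~\cite[Theorem~3.2]{mv}, the
orbit of $t^\mu$ meets $\Gr^{\la'}$ iff $\mu$ is a weight of $V_{\la'}$, and then
the intersection has dimension $\pair{\rho,\la'+\mu}$. Set
\[a_\la=\max\{\pair{2\rho_L,\mu}:\ \mu\ \text{is a weight of}\ V_\la\}.\]
The minimum of the same set is $-a_\la$, since $w_L\rho_L=-\rho_L$.

Let $\kappa$ be the class of a weight of $V_\la$. Suppose that $\theta$ and
$\nu=\theta+\bar\kappa$ have depth at least $N$. We denote by
$\CH_{\theta,\kappa}\subset\CH_\la$ the reduced locally closed substack of pairs
$(z',z)$ with $z'\in Z^\theta$ and $\kappa(x',g)=\kappa$. Its part of type $\la'$
is denoted $\CH_{\theta,\kappa}^{\la'}$.

\begin{lem}
\label{bundle}
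\textup{(a)} The projections
\[Z^\theta\xleftarrow{\ \pi_1\ }\CH_{\theta,\kappa}\xrightarrow{\ \pi_2\ }Z^\nu\]
are fiber bundles with fibers $\Gr^{\leq\la}\cap S_\kappa$ and
$\Gr^{\leq\la^*}\cap S_{-\kappa}$. These fibers are connected.

\textup{(b)} Suppose that $\CH_{\theta,\kappa}^{\la'}$ is nonempty, and let
$d_1(\la'),d_2(\la')$ be the dimensions of its fibers under $\pi_1,\pi_2$. Then
\[d_1(\la')+d_2(\la')\leq\pair{2\rho,\la'}+a_\la.\]

\textup{(c)} Suppose that $\kappa=[\mu]$ for a weight $\mu$ of $V_\la$ with
$\pair{2\rho_L,\mu}=a_\la$. Then the equality holds in \textup{(b)} for
$\la'=\la$, and $d_1(\la),d_2(\la)$ are the dimensions of the fibers in
\textup{(a)}.
\end{lem}

\begin{proof}
(a) By Lemma~\ref{flag}, $\pi_1$ is the bundle with fiber
$\Gr^{\leq\la}\cap S_\kappa$ associated to a $P^-(\bO/t^N)$-torsor over
$Z^\theta$. By Lemma~\ref{reverse}(b,c), the stack $\CH_{\theta,\kappa}$ is also
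the locus of pairs with $z\in Z^\nu$ and $\kappa(x,g^{-1})=-\kappa$. So the same
argument applies to $\pi_2$.

Two weights of $V_\la$ with the same class differ by an element of the coroot
lattice of $L$. Hence a generic central cocharacter of $L$, of the appropriate
sign, contracts $\Gr^{\leq\la}\cap S_\kappa$ to the intersection of
$\Gr^{\leq\la}$ with one connected component of the affine Grassmannian of $L$.
This intersection is a finite union of spherical Schubert varieties of $L$. All
of them contain the unique closed $L(\bO)$-orbit of the component, so their
union is connected.

(b,c) We have $d_1(\la')=\max\pair{\rho,\la'+\mu_1}$ and
$d_2(\la')=\max\pair{\rho,\la'-\mu_2}$, where $\mu_1,\mu_2$ run through the
weights of $V_{\la'}$ of class $\kappa$. These are weights of $V_\la$, and
\[\pair{\rho,\mu_1-\mu_2}=\pair{\rho_L,\mu_1-\mu_2}\leq a_\la.\]
In the situation of (c), the equality is attained at $\mu_1=\mu$,
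$\mu_2=w_L\mu$. The last claim holds since $d_1(\la')$ and $d_2(\la')$ increase
with $\la'$.
\end{proof}

\subsection{Purity and the top cohomology}
\label{purity}
We say that $\nu$ is {\em $\la$-deep} if $\nu$ and all the $\nu-\bar\mu$, for
the weights $\mu$ of $V_\la$, have depth at least $N$.

\begin{prop}
\label{stalk}
Let $Y'$ be a connected component of a stratum $Z^\theta$, let
$\CK=\sH_\la(\IC(Y'))$, and let $\nu$ be $\la$-deep.

\textup{(a)} The complex $\CK|_{Z^\nu}$ lives in perverse degrees at most
$a_\la$.

\textup{(b)} Suppose that $\nu=\theta+\bar\mu$ for a weight $\mu$ of $V_\la$ with
$\pair{2\rho_L,\mu}=a_\la$. Then there is a connected component $Y$ of $Z^\nu$
such that the stalk of $\CK$ at a general point of $Y$ has nonzero cohomology in
degree $a_\la-\dim Y$.
\end{prop}

\begin{proof}
Set $\CF=\IC(Y')\mathbin{\wt\boxtimes}\IC(\Gr^{\leq\la})$, so that
$\CK=\pi_{2!}\CF$.

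(a) By Lemma~\ref{reverse}, $\pi_2^{-1}(Z^\nu)$ is the disjoint union of the
{\em pieces} $\CH^{\la'}_{\nu-\bar\kappa,\kappa}$. Since the orders of pole and
the type are semicontinuous, the pieces are the successive differences in a
finite filtration by closed substacks.

Consider one piece. The restriction of $\IC(Y')$ to $Z^{\nu-\bar\kappa}$ lives
in perverse degrees $\leq0$. The restriction of $\IC(\Gr^{\leq\la})$ to
$\Gr^{\la'}$ has constant cohomology sheaves in degrees
$\leq-\pair{2\rho,\la'}$. If the fibers of a morphism $\pi$ have dimension at
most $d$, then $\pi^*$ and $\pi_!$ raise the top perverse degree by at most
$d$~\cite[4.2.4]{bbd}. So the $!$-direct image of $\CF$ from our piece lives in
perverse degrees at most
\[d_1(\la')+d_2(\la')-\pair{2\rho,\la'}\leq a_\la,\]
by Lemma~\ref{bundle}(b). This proves (a).

(b) Let $\kappa=[\mu]$, and write $d_i=d_i(\la)$. By Lemma~\ref{bundle}(a), the
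preimage of $Y'$ in $\CH_{\theta,\kappa}$ is a connected component of
$\CH_{\theta,\kappa}$. For the same reason, it is also the full preimage of a
connected component $Y$ of $Z^\nu$. Computing its dimension in two ways we get
$\dim Y'+d_1=\dim Y+d_2$. Set
\[n=\dim Y'+\pair{2\rho,\la},\qquad k=a_\la-\dim Y.\]
Then $k+n=2d_2$ by Lemma~\ref{bundle}(c).

Let $z\in Y$ be a general point, and let $\Phi=\pi_2^{-1}(z)$. This is a
projective variety, and it is filtered by closed subsets whose successive
differences are its intersections with the pieces. By the proof of (a), each
difference has no compactly supported cohomology with coefficients in $\CF$ in
degrees above $k$. Let $\Phi_1\subset\Phi_2$ be the consecutive terms with
\[\Phi^\circ:=\Phi_2\smallsetminus\Phi_1=\Phi\cap\CH^\la_{\theta,\kappa}.\]
Then $H_c^{k+1}(\Phi\smallsetminus\Phi_2,\CF)=0$, so that
$H^k(\Phi,\CF)\to H^k(\Phi_2,\CF)$ is surjective. It is therefore enough to show
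that the last group is nonzero in the exact sequence
\begin{equation}
\label{les}
H^{k-1}(\Phi_1,\CF)\to H_c^k(\Phi^\circ,\CF)\to H^k(\Phi_2,\CF).
\end{equation}

We use weights in the sense of mixed Hodge modules~\cite{s}, after pulling back
to a smooth chart of $Z_{\leq\theta+\bar\la}$ through $z$. The complex $\CF$ is
the IC-sheaf of the twisted product of $\ol{Y'}$ and $\Gr^{\leq\la}$, and we
normalize it to be pure of weight $n$. So the first term of~\eqref{les} has
weights at most $k+n-1$. On the other hand, $\pi_1(\Phi^\circ)\subset Y'$ and
$\Phi^\circ$ has type $\la$, so $\CF|_{\Phi^\circ}=\BC[n]$. As
$\dim\Phi^\circ=d_2$, the middle term of~\eqref{les} is the top cohomology
$H_c^{2d_2}(\Phi^\circ)$. It is nonzero and pure of weight $2d_2=k+n$. Thus the
first arrow vanishes, and (b) follows.
\end{proof}

\begin{cor}
\label{step}
Let $\mu$ be a weight of $V_\la$ with $\pair{2\rho_L,\mu}=a_\la$. If
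$\theta\in\Lambda_\GN^+$ has sufficiently large depth, then
$\theta+\bar\mu\in\Lambda_\GN^+$.
\end{cor}

\begin{proof}
Set $\nu=\theta+\bar\mu$. The interval $\nu\leq\nu'\leq\theta+\bar\la$ is a
translate by $\theta$ of a fixed finite set. So we may assume that all its
elements are $\la$-deep.

Let $Y'$ be an untwisted component of $Z^\theta$. By the decomposition theorem,
$\IC(Y')$ is a direct summand of a shift of some $\sH_V(\IC^0)$. Hence
$\CK=\sH_\la(\IC(Y'))$ is a direct summand of a shift of
$\sH_{V_\la\otimes V}(\IC^0)$. It is therefore a locally finite direct sum of
complexes $\IC(Y'')[-j]$, where $Y''$ is a component of $Z^{\nu'}$ and
$\nu'\in\Lambda_\GN^+$.

Take $Y$ as in Proposition~\ref{stalk}(b). Some summand $\IC(Y'')[-j]$ has
nonzero cohomology in degree $a_\la-\dim Y$ at a general point of $Y$. Then
$\nu\leq\nu'$, since $\ol{Y''}\subset Z_{\leq\nu'}$. Also
$\nu'\leq\theta+\bar\la$, since $\CK$ is supported on $Z_{\leq\theta+\bar\la}$.
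So $\nu'$ is $\la$-deep, and $j\leq a_\la$ by Proposition~\ref{stalk}(a).

If $\nu'\neq\nu$, then $Y$ is disjoint from $Y''$. The stalk of $\IC(Y'')$ at a
general point of $Y$ then lives in degrees less than $-\dim Y$, which forces
$j>a_\la$. Thus $\nu=\nu'\in\Lambda_\GN^+$.
\end{proof}

\subsection{The Weyl group}
\label{weyl}
We prove Theorem~\ref{main}(a,b). By Theorem~\ref{GN}(a,b), we have
$\Lambda_\GN^+=\Lambda_X\cap\CV'$ for a Weyl chamber $\CV'\subset\CV$ of
$\Gv_\GN$. Suppose that $\CV'\neq\CV$. Then the boundary of $\CV'$ meets the
interior of $\CV$. So there are a simple coroot $\eta$ of $\Gv_\GN$ and a point
$\theta\in\Lambda_\GN^+$ in the interior of $\CV$ with $\pair{\eta,\theta}=0$.
The multiples of $\theta$ have arbitrarily large depth.

Choose $w\in W$ such that $w^{-1}\rho_L$ is dominant. For every dominant $\la$,
the weight $w\la$ of $V_\la$ maximizes the pairing with $\rho_L$. So does the
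weight $-w_Lw\la$ of $V_{\la^*}$. The images of these two weights in $\Lambda_X$
are opposite, since $w_L$ fixes $\Xi$ pointwise. The coweights $w\la$ span
$\Lambda$, so we may choose $\la$ with $\pair{\eta,w\la}\neq0$. Then one of our
two weights, say $\mu$, satisfies $\pair{\eta,\bar\mu}<0$. By
Corollary~\ref{step}, we have $r\theta+\bar\mu\in\Lambda_\GN^+$ for $r\gg0$. But
this weight has a negative pairing with $\eta$, a contradiction. This proves
(a).

The Weyl group of $\Gv_\GN$ preserves the restriction to $\Xi_\BR$ of an
invariant form on $\gv$, which we can take to be positive on $X^*(T)_\BR$. So it
is generated by the orthogonal reflections in the walls of $\CV'=\CV$. This
proves (b).

\subsection{Torus bundles}
\label{torus}
The Weyl group determines the roots of $\Gv_\GN$ only up to scalars. To find the
scalars we enlarge the torus $\Av$. A similar reduction is used
in~\cite{sv,sw}.

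Choose a free subgroup $M\subset X^*(H)$ of finite index. It gives a surjection
from $H$ to the torus $T_M$ with character lattice $M$. Let
$\wt G=G\times T_M$, and let $\wt X^\bullet$ be the quotient of $\wt G$ by the
graph of this surjection. It is a spherical $\wt G$-variety and a $T_M$-torsor
over $X^\bullet$, so it is quasiaffine. Its ring of functions is finitely
generated~\cite{k3}, and we set $\wt X=\Spec\BC[\wt X^\bullet]$. We mark with a
tilde all the objects attached to $\wt X$.

There is a natural map $\wt X\to X$, and the preimage of $X^\bullet$ is
$\wt X^\bullet$. Every line bundle on the quasiaffine variety $X^\bullet$ has
nonzero sections, so the projection $\wt\Gamma\to M$ is surjective. We have an
exact sequence $0\to\Xi\to\wt\Xi\to M\to0$. Since $T_M$ acts by equivariant
automorphisms, $\wt\CV$ is the preimage of $\CV$. Thus $\wt\Sigma=\Sigma$ and
$\wt L=L\times T_M$. Forgetting the $T_M$-bundle gives a representable morphism
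$f\colon\wt Z\to Z$.

\begin{lem}
\label{finite}
Let $\theta$ be the restriction of $\wt\theta$ to $\Xi$, and let $\wt Y$ be a
connected component of $\wt Z^{\wt\theta}$. Then $f$ is finite on the closure of
$\wt Y$, and it maps $\wt Y$ isomorphically onto a connected component of
$Z^\theta$. All the components of $Z^\theta$ arise exactly once in this way. In
particular, $f_*\IC^{\wt\theta}\cong\IC^\theta$.
\end{lem}

\begin{proof}
Let $z\in Z$. On the open part of $C\smallsetminus c$ where $s$ lands in
$X^\bullet$, the $T_M$-bundle and the lift of $s$ are uniquely determined. At
each of the finitely many remaining points, the extensions of the $T_M$-bundle
form a torsor under $\Hom(M,\BZ)$. Changing the extension translates the local
invariant $\wt p$ by the corresponding element of
$\Hom(M,\BZ)\subset\Hom(\wt\Xi,\BZ)$. A lift of $z$ to $\wt Z_{\leq\wt\theta}$
must satisfy $\wt p\leq\wt\theta$ at $c$, and $\wt p\leq0$ at the other points.
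Since $\wt\Gamma$ maps onto $M$, there are only finitely many such lifts. If
$z\in Z^\theta$, there is exactly one, and it lies in $\wt Z^{\wt\theta}$.

The degree of the $T_M$-bundle is constant on the closure of $\wt Y$, so this
closure is of finite type over $Z_{\leq\theta}$. To see that it is proper, it is
enough to check the valuative criterion for a discrete valuation ring $D$ whose
generic point maps to $\wt Y$. A $D$-point of $Z$ of this kind lands in
$X^\bullet$ on the complement of $c$ and of finitely many closed points of the
regular surface $C_D$. On this complement, the $T_M$-bundle and the lift are
uniquely determined. The given point of $\wt Y$ extends the $T_M$-bundle over
the generic point of $c$. It is now defined outside of a finite set, so it
extends uniquely to $C_D$. Since $\wt X$ is affine, the lift extends uniquely to
$C_D\smallsetminus c$. This proves the finiteness.

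It follows that the images $f(\wt Y)$ are countably many disjoint irreducible
closed subsets covering the smooth stack $Z^\theta$. So they are its connected
components. The map $\wt Y\to f(\wt Y)$ is finite and bijective with smooth
target, hence an isomorphism. The generic stabilizers of $X$ and $\wt X$ are
both isomorphic to $H$, so the untwisted components correspond to each other.
Finally, a finite birational map takes the IC-sheaf to the IC-sheaf.
\end{proof}

\begin{lem}
\label{same}
The positive roots of $\Gv_\GN$ are the restrictions to $\Av$ of the positive
roots of the Gaitsgory--Nadler group of $\wt X$.
\end{lem}

\begin{proof}
By Theorem~\ref{main}(a), the coroots of the latter group lie in $\Xi_\BQ$. So
its derived subgroup together with $\Av$ generates a connected reductive group
$\Gv'$, with maximal torus $\Av$ and dominant chamber $\CV$. An irreducible
module with highest weight $\wt\theta$ restricts to the irreducible
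$\Gv'$-module with highest weight $\theta$.

Let $V$ be a $\Gv$-module, viewed also as a module over $\Gv\times\Tv_M$. The
functor $f_*$ commutes with $\sH_V$ by proper base change. By
Lemma~\ref{finite} and Theorem~\ref{GN}(b), for every
$\theta\in\Lambda_X\cap\CV$ the multiplicity of the highest weight $\theta$ in
$V$ is the same for $\Gv_\GN$ and for $\Gv'$. Set
\[E=\prod_\beta(1-e^{-\beta})-\prod_{\beta'}(1-e^{-\beta'})\in\BZ[\Lambda_X],\]
where $\beta$ and $\beta'$ run through the positive roots of $\Gv_\GN$ and of
$\Gv'$. By the Weyl character formula, $E\cdot\ch(V|_{\Av})$ has no exponents in
$\CV$.

Suppose that $E\neq0$. Take a generic $\ell$ in the interior of the cone spanned
by $\Gamma$, and let $\varepsilon$ be the exponent of $E$ maximizing $\ell$. The
only weight of $V_\la|_{\Av}$ maximizing $\ell$ is $\bar\la$. Therefore
$\bar\la+\varepsilon$ is an exponent of $E\cdot\ch(V_\la|_{\Av})$. It lies in
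$\CV$ when $\la$ is sufficiently regular, a contradiction. So $E=0$. Both sets
of positive roots lie in one open half-space. Taking logarithms of the two
products, we see that these sets coincide.
\end{proof}

\subsection{Some root combinatorics}
\label{roots}
Let $\mv\subset\gv$ be the centralizer of $2\rho_L$. For
$\beta\in\Lambda_X\otimes\BQ$, let $\mv_\beta$ be the corresponding weight space
of $\Av$.

\begin{lem}
\label{weights}
Let $\sigma\in\Sigma$.

\textup{(a)} We have $\mv_0=\tv$ and $\mv_{2\beta_\sigma}=0$. The space
$\mv_{\beta_\sigma}$ is the sum of the root spaces of $\gv$ corresponding to
$\Ass(\sigma)$.

\textup{(b)} For the variety $\wt X$ we also have $\mv_{\beta_\sigma/2}=0$.
\end{lem}

\begin{proof}
(a) The coroots vanishing on $\Xi$ are those of $L$, and none of them is
orthogonal to $\rho_L$. So $\mv_0=\tv$. Let $e$ be a root vector of $\Gv_X$ for
$\beta_\sigma$. The corresponding $\mathfrak{sl}_2$ lies in $\mv$ and acts on
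$\bigoplus_{r\in\BQ}\mv_{r\beta_\sigma}$, with $\sigma$ acting on the $r$-th
summand by $2r$. Hence the maps
\[\tv\xrightarrow{\ad e}\mv_{\beta_\sigma}\xrightarrow{\ad e}\mv_{2\beta_\sigma}\]
are surjective. By Theorem~\ref{KS}, the image of the first one is the sum of
the root spaces corresponding to $\Ass(\sigma)$, and this sum commutes with $e$.

(b) Fix $\delta\in\Ass(\sigma)$. Suppose that there is a coroot $\gamma$ of $G$,
orthogonal to $\rho_L$, such that $\delta-2\gamma$ vanishes on $\wt\Xi$. A power
of any $B$-semiinvariant section of an equivariant line bundle on $X^\bullet$ is
a function on $\wt X^\bullet$. So $\delta-2\gamma$ vanishes on the weight of any
such section. We use two kinds of sections.

First, the anticanonical bundle has a $B$-semiinvariant section of weight
$2\rho-2\rho_L$, see~\cite[\S4]{b2}. As $\delta$ and $\gamma$ are orthogonal to
$\rho_L$, we get $\pair{\rho,\delta}=2\pair{\rho,\gamma}$. Thus the height of
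$\delta$ is even. Now we go through the list of spherical roots,
see~\cite[\S1.1]{bl} or~\cite{ks}. The simple roots of the support of $\sigma$
are numbered as in Bourbaki.
\[\begin{array}{l|l|c}
\text{support}&\sigma&\text{height of }\delta\\ \hline
A_1&\alpha_1&1\\
A_1\times A_1&\alpha_1+\alpha_1'&1\\
B_n,\ n\geq2&\alpha_1+\ldots+\alpha_n&2n-1\\
B_3&\alpha_1+2\alpha_2+3\alpha_3&3\\
C_n,\ n\geq3&\alpha_1+2\alpha_2+\ldots+2\alpha_{n-1}+\alpha_n&2n-1\\
F_4&\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4&11\\
G_2&2\alpha_1+\alpha_2&5\\ \hline
A_n,\ n\geq2&\alpha_1+\ldots+\alpha_n&n\\
D_n,\ n\geq3&2\alpha_1+\ldots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n&n-1\\
G_2&\alpha_1+\alpha_2&4
\end{array}\]
Only the last three lines remain. In each of them $\alpha_1^\vee$ occurs in
$\delta$ with coefficient $1$, and $\alpha_1$ is not orthogonal to $\sigma$, so
it is not a root of $L$.

Second, we use colors, that is, the $B$-stable prime divisors of $X^\bullet$. We
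recall three facts about them~\cite{l},~\cite[\S30]{t}. A simple root moves some
color iff it is not a root of $L$. Two different simple roots move a common
color only if both are spherical roots, or else they are orthogonal and their
sum is a spherical root. Finally, a multiple of a color $\mathsf D$ is the
divisor of a $B$-semiinvariant section whose weight is, modulo characters of
$G$, a positive multiple of the sum $\omega_{\mathsf D}$ of the fundamental
weights of the simple roots moving $\mathsf D$. It follows that
$\pair{\omega_{\mathsf D},\delta}=2\pair{\omega_{\mathsf D},\gamma}$ is even.

Let $\mathsf D$ be a color moved by $\alpha_1$. We claim that no other simple
root in the support of $\sigma$ moves $\mathsf D$. In type $D_n$ all of them are
roots of $L$~\cite[\S1.1]{bl}. In type $G_2$, the roots $\alpha_1,\alpha_2$ are
not orthogonal, and they cannot both be spherical since $\Sigma$ is linearly
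independent. In type $A_n$, the roots $\alpha_2,\ldots,\alpha_{n-1}$ are roots
of $L$. If $\alpha_n$ moved $\mathsf D$, then either $\alpha_1$, or else
$\alpha_1+\alpha_n$ with $n\geq3$, would be a spherical root. This root would be
different from $\sigma$ and would have a positive inner product with $\sigma$,
which is impossible.

Thus $\pair{\omega_{\mathsf D},\delta}=1$, a contradiction.
\end{proof}

\subsection{The roots of $\Gv_\GN$}
\label{end}
We prove Theorem~\ref{main}(c,d). Let $\sigma\in\Sigma$. By
Theorem~\ref{main}(a,b), the corresponding simple root of $\Gv_\GN$ is
$r\beta_\sigma$ for some $r>0$, and its coroot is $\sigma/r$. Both
$r\beta_\sigma$ and $\beta_\sigma$ are restrictions of coroots of $G$. Therefore
\[2r=\pair{\sigma,r\beta_\sigma}\in\BZ,\qquad
2/r=\pair{\sigma/r,\beta_\sigma}\in\BZ,\]
and $r\in\{\frac12,1,2\}$. By Theorem~\ref{GN}(c), the Lie algebra of $\Gv_\GN$
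lies in $\mv$, so $\mv_{r\beta_\sigma}\neq0$. For the variety $\wt X$,
Lemma~\ref{weights} now gives $r=1$. By Lemma~\ref{same}, the same is true for
$X$. This proves (c).

Let $e_\sigma\in\mv_{\beta_\sigma}$ be a root vector of $\Gv_\GN$. As in the
proof of Lemma~\ref{weights}(a), the map
$\ad e_\sigma\colon\tv\to\mv_{\beta_\sigma}$ is surjective. So $e_\sigma$ has a
nonzero component in each root space corresponding to $\Ass(\sigma)$. By
Theorem~\ref{KS}(b), a single element of $\Tv$ takes all the $e_\sigma$ to the
simple root vectors of $\Gv_X$. It fixes $\Av$ and the coroots $\sigma$. The
third member of an $\mathfrak{sl}_2$-triple is determined by the first two, and
the Lie algebra of either group is generated by these triples and by the Lie
algebra of $\Av$. Hence our element conjugates $\Gv_\GN$ to $\Gv_X$. The last
claim of (d) follows from Theorem~\ref{KS}(c), since $\Tv\subset\check L$.

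The proof of Theorem~\ref{main} is complete.

\section{Complements}

\subsection{Multiplicities}
Let $\rho_X$ be the half-sum of the positive roots of $\Gv_X$. For a
$\Gv$-module $V$, let $V(\nu,k)$ be the sum of the weight spaces of $V$ whose
weights $\mu$ satisfy $\bar\mu=\nu$ and $\pair{2\rho_L,\mu}=k$.
Theorems~\ref{GN} and~\ref{main} and the Weyl character formula give the
complete decomposition of the Hecke translates.

\begin{cor}
\label{mult}
For $\theta\in\Lambda_X\cap\CV$, the multiplicity of $\IC^\theta$ in
${}^p\!H^k\sH_V(\IC^0)$ equals
\[\sum_{w\in W_X}(-1)^w\dim V\big(w(\theta+\rho_X)-\rho_X,\,k\big).\]
\end{cor}

Suppose that $\Xi$ has full rank and that all the simple roots of $G$ are
spherical. Then $L=T$ and $\Gv_X=\Gv$, and we get
$\sH_\la(\IC^0)\cong\IC^\la$. For $X=(\SO_{N-1}\times\SO_N)/\SO_{N-1}$ this is
the quasimap version of~\cite[Corollary~2.6.3]{bft}.

\subsection{Functoriality}
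\label{funct}
By Theorem~\ref{main}(d), the $\Tv$-conjugacy class of $\Gv_\GN$ depends only on
the pair $(\Xi_\BQ,\Sigma)$. The next corollary, together with
Theorem~\ref{main}(b), gives the properties of $\Gv_\GN$ that are taken as
axioms in~\cite[\S3.2]{sv}, with all the inclusions understood up to
conjugation by $\Tv$.

\begin{cor}
\textup{(a)} The group $\Gv_\GN$ depends only on the open orbit of $X$.

\textup{(b)} The group attached to an affine boundary degeneration $X_\Theta$,
$\Theta\subset\Sigma$, is the Levi subgroup of $\Gv_\GN$ with simple coroots
$\Theta$.

\textup{(c)} If $X^\bullet$ is parabolically induced from a standard Levi
subgroup of $G$, then $\Gv_\GN$ lies in the dual Levi subgroup of $\Gv$.

\textup{(d)} If the open orbit of an affine spherical variety $X_1$ is the
quotient of $X^\bullet$ by a torus of $G$-automorphisms, then the group attached
to $X_1$ is contained in $\Gv_\GN$ and has the same derived subgroup.
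\end{cor}

\begin{proof}
The pair $(\Xi_\BQ,\Sigma)$ depends only on the open orbit. A boundary
degeneration replaces it by $(\Xi_\BQ,\Theta)$. In (c), the spherical roots, and
hence the sets $\Ass(\sigma)$, are supported on the simple roots of the Levi
subgroup. In (d), the space $\Xi_\BQ$ is replaced by a subspace, and $\Sigma$
does not change. Now all the claims follow from the description of $\Gv_X$ in
Theorem~\ref{KS}.
\end{proof}

\subsection{An example}
Let $X=\GL_{2n+1}/\Sp_{2n}$, which is not wavefront. Here $\Xi$ has full rank,
$L=T$, and the spherical roots are $\alpha_i+\alpha_{i+1}$, $1\leq i\leq2n-1$.
So $\Lambda_X\cap\CV$ consists of the $\theta\in\BZ^{2n+1}$ with
$\theta_i\geq\theta_{i+2}$ for all $i$. Such a sequence is the shuffle
\[(\mu_1,\nu_1,\mu_2,\ldots,\nu_n,\mu_{n+1})\]
of a dominant weight $\mu$ of $\GL_{n+1}$ and a dominant weight $\nu$ of
$\GL_n$. Considering only the supports of the Hecke translates, one reaches only
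the nonincreasing shuffles. Theorem~\ref{main} shows that all the shuffles
occur, and that $\Gv_\GN=\GL_{n+1}\times\GL_n$. The multiplicity of $\IC^\theta$
in $\sH_\la(\IC^0)$ is the multiplicity of $V_\mu\boxtimes V_\nu$ in the
restriction of $V_\la$. For partitions, this is the Littlewood--Richardson
coefficient $c^\la_{\mu\nu}$.

\begin{thebibliography}{CDMN}

\bibitem[BBD]{bbd} A.~Beilinson, J.~Bernstein, P.~Deligne, {\em Faisceaux
pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem[BZSV]{bzsv} D.~Ben-Zvi, Y.~Sakellaridis, A.~Venkatesh, {\em Relative
Langlands duality}, arXiv:2409.04677.

\bibitem[BFT]{bft} A.~Braverman, M.~Finkelberg, R.~Travkin, {\em Orthosymplectic
Satake equivalence}, arXiv:1912.01930.

\bibitem[BL]{bl} P.~Bravi, D.~Luna, {\em An introduction to wonderful varieties
with many examples of type $F_4$}, J. Algebra {\bf 329} (2011), 4--51.

\bibitem[B1]{b1} M.~Brion, {\em Vers une g\'en\'eralisation des espaces
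sym\'etriques}, J. Algebra {\bf 134} (1990), 115--143.

\bibitem[B2]{b2} M.~Brion, {\em Curves and divisors in spherical varieties}, in:
Algebraic groups and Lie groups, Cambridge Univ. Press (1997), 21--34.

\bibitem[CDMN]{cdmn} T.-H.~Chen, S.~K.~Devalapurkar, M.~Macerato, D.~Nadler,
{\em Relative Langlands duality for linear periods}, arXiv:2610.31771.

\bibitem[CN]{cn} T.-H.~Chen, D.~Nadler, {\em Real groups, symmetric varieties
and Langlands duality}, preprint (2024).

\bibitem[CY]{cy} T.-H.~Chen, L.~Yi, {\em Singularities of orbit closures in loop
spaces of symmetric varieties}, arXiv:2310.20006.

\bibitem[GN]{gn} D.~Gaitsgory, D.~Nadler, {\em Spherical varieties and Langlands
duality}, Mosc. Math. J. {\bf 10} (2010), 65--137.

\bibitem[K1]{k1} F.~Knop, {\em The Luna--Vust theory of spherical embeddings},
in: Proceedings of the Hyderabad Conference on Algebraic Groups (1991),
225--249.

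\bibitem[K2]{k2} F.~Knop, {\em The asymptotic behavior of invariant collective
motion}, Invent. Math. {\bf 116} (1994), 309--328.

\bibitem[K3]{k3} F.~Knop, {\em \"Uber Hilberts vierzehntes Problem f\"ur
Variet\"aten mit Kompliziertheit eins}, Math. Z. {\bf 213} (1993), 33--36.

\bibitem[KS]{ks} F.~Knop, B.~Schalke, {\em The dual group of a spherical
variety}, Trans. Moscow Math. Soc. {\bf 78} (2017), 187--216.

\bibitem[L]{l} D.~Luna, {\em Vari\'et\'es sph\'eriques de type $A$}, Publ. Math.
IH\'ES {\bf 94} (2001), 161--226.

\bibitem[LV]{lv} D.~Luna, Th.~Vust, {\em Plongements d'espaces homog\`enes},
Comment. Math. Helv. {\bf 58} (1983), 186--245.

\bibitem[MV]{mv} I.~Mirkovi\'c, K.~Vilonen, {\em Geometric Langlands duality and
representations of algebraic groups over commutative rings}, Ann. of Math.
{\bf 166} (2007), 95--143.

\bibitem[S]{s} M.~Saito, {\em Mixed Hodge modules}, Publ. Res. Inst. Math. Sci.
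{\bf 26} (1990), 221--333.

\bibitem[SV]{sv} Y.~Sakellaridis, A.~Venkatesh, {\em Periods and harmonic
analysis on spherical varieties}, Ast\'erisque {\bf 396} (2017).

\bibitem[SW]{sw} Y.~Sakellaridis, J.~Wang, {\em Intersection complexes and
unramified $L$-factors}, J. Amer. Math. Soc. {\bf 35} (2022), 799--910.

\bibitem[T]{t} D.~Timashev, {\em Homogeneous spaces and equivariant embeddings},
Encyclopaedia Math. Sci. {\bf 138}, Springer (2011).

\end{thebibliography}

\end{document}
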